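\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}

\begin{document}

\title{On deformations of Lagrangian tori in symplectic 4--manifolds}
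\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider closed symplectic 4--manifolds with $b^+=1$, and we extend McDuff's theorem that deformation implies isotopy to pairs consisting of a symplectic form and a Lagrangian torus. We prove that (i) a Lagrangian torus survives, up to smooth isotopy, every deformation of the symplectic form and (ii) two Lagrangian tori which can be joined while the form is allowed to vary are Lagrangian isotopic for the original form, up to a symplectomorphism. Thus, the Lagrangian knot types of tori depend only on the deformation class. As an application, we classify Lagrangian tori up to Lagrangian isotopy in ruled surfaces of any genus, with any number of blowups and any symplectic form.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Lagrangian knotting of tori in dimension four has been studied since the early nineties; see~\cite{EP97} for the origins of the problem. Luttinger~\cite{Lu95} showed that many knotted tori in $\R^4$ have no Lagrangian representative, and Vidussi~\cite{Vi06} found infinitely many homologous, smoothly knotted Lagrangian tori in a manifold with $b^+>1$. Completing a program begun in Ivrii's thesis~\cite{Iv03}, Dimitroglou Rizell, Goodman and Ivrii~\cite{DGI16} proved that $\R^4$, $\mathbb{CP}^2$ and the monotone $S^2\times S^2$ contain a unique Lagrangian torus up to Lagrangian isotopy. A recent preprint~\cite{CP26} classifies the monotone tori of $\mathbb{CP}^2$ up to Hamiltonian isotopy. One of the tools of~\cite{DGI16} is the inflation procedure of Lalonde and McDuff~\cite{LM96}. It was used by McDuff~\cite{McD98} and Li--Liu~\cite{LL01} to show that, when $b^+=1$, cohomologous and deformation equivalent symplectic forms are isotopic. Li and Wu~\cite{LW12} developed inflation relative to a Lagrangian sphere, and inflation relative to a torus was carried out in~\cite{DGI16,CS15} for the monotone $S^2\times S^2$. In general, along a deformation the curves needed for inflation cannot be kept away from a Lagrangian torus. In this paper we show that the theorem of McDuff and Li--Liu nevertheless holds relative to any such torus.

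Let $X$ be a closed, connected 4--manifold with $b^+=1$, and let $\cS$ be a connected component of the space of symplectic forms on $X$. We denote by $\cL$ the space of pairs $(\om,L)$, where $\om\in\cS$ and $L\subset X$ is an embedded $\om$--Lagrangian torus. If $a\in H^2(X;\R)$ is the class of a form in $\cS$, we let $\cL_a\subset\cL$ consist of the pairs with $[\om]=a$. Our main theorem compares the two spaces.

\begin{thm}\label{t:main}
The inclusion $\cL_a\subset\cL$ induces a bijection between the sets of path components.
\end{thm}

Moser's theorem and the results of~\cite{McD98,LL01} just quoted turn this into a statement about a fixed form.

\begin{cor}\label{c:main}
Let $(X,\om)$ be a closed symplectic 4--manifold with $b^+=1$.
\begin{enumerate}
\item If $\om'$ is joined to $\om$ by a path of symplectic forms, every $\om$--Lagrangian torus is smoothly isotopic to an $\om'$--Lagrangian torus.
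\item If $(\om,L_0)$ and $(\om,L_1)$ are joined by a path in $\cL$, then $L_0$ is Lagrangian isotopic in $(X,\om)$ to $\psi(L_1)$, where $\psi$ is a symplectomorphism smoothly isotopic to the identity.
\end{enumerate}
\end{cor}

These results apply, for instance, to Enriques and Dolgachev surfaces, to surfaces of general type with $p_g=0$, and to their blowups. Part~(1) fails for spheres, whose homology class must have zero area. Lagrangian isotopy cannot be replaced by Hamiltonian isotopy in Part~(2), as the Clifford and Chekanov tori show.

To state our application we need a definition. An embedded loop $\gamma$ in a symplectic 4--manifold is isotropic, so it has a neighborhood symplectomorphic to one of $S^1\times\{0\}$ in $T^*S^1\times\C$. In coordinates $(q,p,y)$ we call $\{p=p_0,\ |y|=\ep\}$, with $|p_0|$ and $\ep>0$ small, a \textbf{thin torus} around $\gamma$. Two such charts are isotopic up to the maps $(q,p,y)\mapsto(-q,-p,y)$ and $(q,p,y)\mapsto(q,p-k\pi|y|^2,e^{2\pi ikq}y)$, which permute the thin tori. Moreover, homotopic embedded loops are isotopic. Hence the Lagrangian isotopy class of a thin torus depends only on the unoriented free homotopy class of $\gamma$.

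\begin{thm}\label{t:ruled}
Let $X$ be an $S^2$--bundle over a closed, oriented surface, or a blowup of one, with any symplectic form. Then, every Lagrangian torus in $X$ is Lagrangian isotopic to a thin torus. The Lagrangian isotopy classes of tori correspond bijectively to the unoriented free homotopy classes of loops in the base.
\end{thm}

In Theorem~\ref{t:ruled} the symplectomorphism of Corollary~\ref{c:main} disappears because it preserves the classes of thin tori. We do not know the answer to the following.

\begin{question}
Can one always take $\psi$ to be the identity in Corollary~\ref{c:main}(2)?
\end{question}

Here is the plan of the paper. In Section~\ref{s:limits} we stretch the neck along $L$ and determine the limits of the curves used for inflation, for a generic path of almost complex structures. The answer changes at certain \emph{walls}, where an embedded plane of Maslov index zero appears. In Section~\ref{s:forms} we inflate along the limits away from the walls. In Section~\ref{s:walls} we cross the walls, using a circle action near the plane, and we prove Theorem~\ref{t:main}. Theorem~\ref{t:ruled} is proved in Section~\ref{s:ruled}, where we follow the strategy of~\cite{DGI16} and use Theorem~\ref{t:main} in place of the inflation argument given there.

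\section{Limits of holomorphic curves}\label{s:limits}

The goal of this section is to prove Propositions~\ref{p:nowall} and~\ref{p:wall}. Let $\om_t$, $t\in\R$, be a path in $\cS$ which is constant for $t\le0$ and for $t\ge1$, and let $L$ be a torus which is Lagrangian for every $t$. We assume that all the forms equal $dp_1\wedge dq_1+dp_2\wedge dq_2$ on a fixed neighborhood $U=U_{\varrho_0}$ of $L$, where
\[
U_\varrho=(\R^2/\Z^2)\times\{|p|\le\varrho\}.
\]
We write $L_p=(\R^2/\Z^2)\times\{p\}$. Since $[L]^2=\om_t(L)=0$ and $b^+=1$, we have $[L]=0$ in $H_2(X;\R)$.

\subsection*{The local model}
On $U$ we use the almost complex structures given by $\partial_{p_i}\mapsto\lambda\,\partial_{q_i}$, where $\lambda$ is a positive function of $|p|$. Let $J_t$ be a path of $\om_t$--compatible structures on $X\setminus L$ with $\lambda=1/|p|$ on $U\setminus L$. This makes $U\setminus L$ a negative cylindrical end, on which we measure with the metric $|p|^{-2}dp^2+dq^2$. Fix a smooth, even, positive function $\lambda_1$ with $\lambda_1(x)=1/x$ for $x\ge1$. For large integers $R$, let $J_t^R$ be the smooth structure on $X$ obtained from $J_t$ by taking $\lambda=R\lambda_1(R|p|)$. Letting $R\to\infty$ stretches the neck.

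Let $\gamma\subset L$ be a closed geodesic through $q_0$ with primitive direction $v\in\Z^2$, and let $e=v/|v|$, $e'$ be a positive orthonormal basis. Put
\[
r=p\cdot v,\qquad y=p\cdot e'+i\,(q-q_0)\cdot e'.
\]
The function $y$ maps $U$ to a cylinder. Near $\{y=0\}$ we have coordinates $(r,\theta,y)$, where $\theta\in\R/\Z$ runs along $\gamma$, and $\om_t=dr\wedge d\theta+d\re y\wedge d\im y$. For every $\lambda$ the following properties are immediate:
\begin{enumerate}
\item[(a)] translations in $q$ are holomorphic;
\item[(b)] the level sets of $y$ and those of $(r,\theta)$ are holomorphic curves;
\item[(c)] the form $dq_1\wedge dq_2-\lambda^2dp_1\wedge dp_2$ vanishes on complex lines.
\end{enumerate}

\subsection*{Punctured curves}
By a curve in $X\setminus L$ we mean a connected $J_t$--holomorphic curve of finite energy, possibly closed. Each of its ends has a direction $v$, a multiplicity $k\ge1$ and lies over a geodesic $\gamma$ as above. It is a graph $y=s(r,\theta)$, with $0<r\le r_0$ and $\theta\in\R/k\Z$. The functions $\re s/r$, $\im s$ and their derivatives in $\log r$ and $\theta$ are $O(r^\beta)$ for some $\beta\in(0,1)$~\cite{Bo02}. The \textbf{position} of the end is $\pos=\det(v,q_0)\in\R/\Z$. We say that ends are \textbf{parallel} if their directions agree up to sign.

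Let $\chi(C)$ be the Euler characteristic of the punctured domain of $C$, and let $c_1(C)$ be the Chern number relative to the frame $\partial_{q_1},\partial_{q_2}$. When the positions are free to move, the index of $C$ is~\cite{DGI16}
\[
\ind(C)=-\chi(C)+2c_1(C).
\]
Let $Q(C,C')$ be the intersection number of $C$ with a copy of $C'$ which is displaced, near $L$, by a small generic translation. The normal bundle of an immersed curve has Euler number $c_1(C)-\chi(C)$ relative to this framing. For a simple curve $C$ we define
\[
w(C)=Q(C,C)-c_1(C)+\chi(C),
\]
so that
\begin{equation}\label{e:adj}
Q(C,C)+c_1(C)=\ind(C)+w(C),\qquad 2Q(C,C)=\ind(C)-\chi(C)+2w(C).
\end{equation}

\begin{lemma}\label{l:pos}
If $C\ne C'$ are simple then $Q(C,C')\ge0$. Equality implies that they are disjoint and have no ends over the same oriented geodesic. Moreover,
\[
w(C)\ge2\delta(C)+\sum_{\text{ends}}(k-1),
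\]
where $\delta(C)\ge0$ is the count of singularities, which vanishes only if $C$ is embedded.
\end{lemma}

\begin{proof}
By the relative intersection and adjunction formulas~\cite{Hu02,Si08}, $Q(C,C')$ is the number of intersections plus the linking numbers of the braids cut out by the ends, and $w(C)$ is $2\delta(C)$ plus the writhes of these braids. The difference of two branches over the same oriented geodesic is asymptotic to a nonzero decaying mode of the linearized equation. This is Siefring's asymptotic formula~\cite{Si08}, whose proof uses only exponential convergence and so covers the Morse--Bott case. Writing $u=p\cdot e$, $x=q\cdot e$ and $y=y_1+iy_2$, the equation is
\[
\partial_xy_2=\partial_uy_1,\qquad \partial_xy_1=-u^2\partial_uy_2.
\]
Its decaying modes are $(u^{\nu+1}f_1(x),u^\nu f_2(x))$ with $\nu>0$, $f_2'=(\nu+1)f_1$ and $f_1'=-\nu f_2$. They all have positive winding number. Hence the linking numbers are positive, and an end of multiplicity $k$ has writhe at least $k-1$.
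\end{proof}

\subsection*{Stretching the neck}
Let $S_n$ be connected, embedded $J_{t_n}^{R_n}$--holomorphic curves in a class $A$, with $t_n\to t$ and $R_n\to\infty$. By~\cite{BEHWZ03,CM05} a subsequence converges to a holomorphic building. Its top level is a nodal curve in $X\setminus L$, with nonconstant components $u_\alpha$. These cover distinct simple curves $C_i$ with total multiplicities $m_i$, and we call $T=\sum m_iC_i$ a \textbf{limit} of class $A$ at time $t$.

We will not need the lower levels. Instead we use the components $\Ga$ of $S_n\cap U_\varrho$, for $\varrho$ small and $n$ large, which we call \textbf{inner pieces}. Their boundary circles correspond to the ends of the $u_\alpha$, and after passing to a subsequence this correspondence does not depend on $n$. The boundary circles are essential in $U$, so an inner piece has at least two of them and $\chi(\Ga)\le0$. Let $\Delta(T)$ be the convex lattice polygon whose outer normals are the directions of the ends of $T$, the lattice length of a side being the total multiplicity in that direction. It has zero area exactly when all the ends are parallel. Set
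\[
I(A)=A^2+c_1(A).
\]

\begin{lemma}\label{l:inner}
\begin{enumerate}
\item The ends corresponding to an inner piece satisfy $\sum kv=0$ and $\sum k\pos\in\frac12\Z$.
\item If these ends are parallel they lie over the same geodesic. On the inner piece we then have $\re y=O(\varrho^{1+\beta})$ and $\im y=O(\varrho^\beta)$.
\item We have $c_1(A)=\sum m_ic_1(C_i)$. If $T'$ is a limit of class $A'$ at the same time, then
\[
A\cdot A'=Q(T,T')+2\Area(\Delta(T),\Delta(T')),
\]
where the last term is the mixed area. In particular, $A^2=Q(T,T)+2\Area\Delta(T)$.
\item We have $I(A)\ge\sum\ind(u_\alpha)-\sum\chi(\Ga)$, with equality only if the top level has no nodes. If $u_\alpha$ covers $C_i$ with degree $d$, then $\ind(u_\alpha)\ge d\ind(C_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first relation says that $\partial\Ga$ is null-homologous. The second is the Menelaus relation (cf.~\cite{Mi17}). The map $p\colon\Ga\to\{|p|\le\varrho\}$ has degree zero, because it sends each boundary circle into a short arc. By~(c) we get $\int_\Ga dq_1\wedge dq_2=0$. Up to sign and modulo $\frac12\Z$, this integral tends to $\sum k\pos$ as $n\to\infty$ and then $\varrho\to0$.

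(2) By~(b) the map $y|_\Ga$ is constant or has positive local degrees. It sends $\partial\Ga$ into a union of small, disjoint rectangles of the stated size. Over the complement of the rectangles its degree is constant, and therefore zero because $y(\Ga)$ is bounded. So $y(\Ga)$ lies in the rectangles, and in only one of them since $\Ga$ is connected.

(3) The first formula is clear. For the second, intersect $S_n$ with a translated copy of $S'_n$. The intersections outside $U_\varrho$ contribute $Q(T,T')$. Two chains in $U_\varrho$ with the same boundary differ by a multiple of $[L]$, which has zero intersection with the inner pieces by the proof of~(1). So the contribution of $U_\varrho$ depends only on the directions and multiplicities of the ends. We can compute it with algebraic curves in $(\C^*)^2$ having Newton polygons $\Delta(T)$ and $\Delta(T')$, and the formula follows from Bernstein's theorem~\cite{Be75}.

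(4) By adjunction $I(A)=-\chi(S_n)+2c_1(A)$. Both terms are additive when we cut $S_n$ along $\partial U_\varrho$. Smoothing nodes, including those on stable constant components, lowers the Euler characteristic. The last claim is the Riemann--Hurwitz formula.
\end{proof}

\subsection*{Generic paths}
Fix, in $X\setminus U$, disjoint loops representing a basis of $H_1(X;\Z)/\text{torsion}$ and a sequence of distinct points not on the loops. We regard them as constraints, of codimension $1$ and $2$ respectively. Let $\bx(A)$ consist of the loops and of the first $(I(A)-b_1(X))/2$ points. The next statement follows from Taubes' work~\cite{Ta00} and the wall-crossing formula; see~\cite[Lemmas~2.3, 3.3 and Theorem~2.9]{LL01} and the proofs of~\cite[Lemmas~1.1 and~2.2]{McD98}.

\begin{thm}\label{t:GT}
Let $b$ be a rational class represented by a form in $\cS$, and let $A=\PD(Nb)$ with $N$ sufficiently large and divisible. For a generic path of compatible almost complex structures, the connected, embedded curves in class $A$ meeting $\bx(A)$ form a smooth 1--manifold, proper over the parameter line. For almost all $t_-<t_+$ it contains an arc over $[t_-,t_+]$ joining a curve at time $t_-$ to a curve at time $t_+$.
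\end{thm}

We call these classes \textbf{admissible}. They satisfy $A^2>0$, and $A\cdot E>0$ for every exceptional class $E$. A \textbf{constrained} curve is one as in Theorem~\ref{t:GT}.

Every curve leaves $U$, by the maximum principle. Hence, perturbing $J_t$ outside $U$, the universal moduli spaces of simple curves are manifolds on which the positions and the evaluation maps are submersions. By the Sard--Smale theorem we may choose the path so that Theorem~\ref{t:GT} applies to $J_t^R$ for all $R$ and all admissible classes, and so that the following holds.

\begin{enumerate}
\item[(G)] Suppose that distinct simple $J_t$--curves $C_i$ together meet constraints of total codimension $I\ge0$. Let $\rk$ be the rank of the group of integer combinations of the positions of their ends which are rational. Then
\[
\sum\ind(C_i)\ge I+\rk-1.
\]
For $t$ outside a countable set, $\sum\ind(C_i)\ge I+\rk$.
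\end{enumerate}

Thus simple curves have index at least $-1$, and at each time at most one of them has index $-1$. We call $t$ a \textbf{wall} if there is a plane $Z$ with $\ind(Z)=-1$ and $w(Z)=0$. Such a plane is embedded, its end is simple, $c_1(Z)=0$ and $Q(Z,Z)=-1$. By~\eqref{e:adj}, the only simple curves with $Q(C,C)<0$ are these planes and the exceptional spheres.

The next proof is a variant of Hutchings' index inequality~\cite{Hu02}.

\begin{prop}\label{p:nowall}
Let $T=\sum m_iC_i$ be a limit of constrained curves at a time $t$ which is not a wall. Then, all the ends of $T$ are parallel, and each $C_i$ is embedded and satisfies $c_1(C_i)\ge\chi(C_i)$. For $t$ outside a countable set, $T$ has no ends.
\end{prop}

\begin{proof}
Write $\ind_i$, $w_i$, $Q_{ij}$ for the invariants of the $C_i$, and set
\[
e_i=(m_i-1)(\ind_i+m_iQ_{ii})+m_iw_i+m_i\sum_{j\ne i}m_jQ_{ij}.
\]
Lemma~\ref{l:inner}(3) and~\eqref{e:adj} give $I(A)=\sum\ind_i+\sum e_i+2\Area\Delta(T)$. Therefore~(G) implies
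\begin{equation}\label{e:budget}
\sum e_i+2\Area\Delta(T)+\rk\le1.
\end{equation}
By Lemma~\ref{l:inner}(1), $\rk\ge1$ if $T$ has ends. If $C_i$ is an exceptional sphere, then $e_i=m_i(1+A\cdot C_i)\ge2$. All the other curves have $Q_{ii}\ge0$. So $e_i\ge m_iw_i$ if $\ind_i\ge0$, while $e_i\ge1-m_i+m_iw_i$ if $\ind_i=-1$. For $t$ outside a countable set all indices are nonnegative and~\eqref{e:budget} holds with right-hand side $0$. Then $\rk=0$, which proves the last claim.

Suppose first that every $e_i$ is nonnegative. If $T$ has ends, \eqref{e:budget} forces $e_i=0$ for all $i$ and $\Area\Delta(T)=0$. If not, $\sum e_i$ is even and we reach the same conclusion. Hence no $C_i$ is an exceptional sphere, and $w_i=0$ for all $i$.

Suppose now that some $e_i$ is negative. The corresponding curve $W$, of multiplicity $d$, is the only one of index $-1$, and $w(W)=0$. Inequality~\eqref{e:budget} gives
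\begin{equation}\label{e:budget2}
\sum_{C_i\ne W}e_i+2\Area\Delta(T)+\rk\le d.
\end{equation}
Since its index is odd, $W$ has an end, over some geodesic $\gamma$. So $\Delta(T)$ has a side of length at least $d$. If it had positive area we would get $2\Area\Delta(T)\ge d$, contradicting $\rk\ge1$. Therefore all the ends are parallel.

By~(G), $W$ has no other end over $\gamma$. For $C_i\ne W$ let $\nu_i$ be the number of ends of $C_i$ over $\gamma$, and let $K_i$ be the sum of their multiplicities. Lemma~\ref{l:inner}(1) and~(2) give $\sum m_iK_i\ge d$. We have $\rk\ge\sum\nu_i$, and applying~(G) to the pair $W,C_i$ we get $\ind_i\ge\nu_i$. Unless $C_i$ is an exceptional sphere, Lemma~\ref{l:pos} now yields
\[
e_i+\nu_i\ge m_i\nu_i+m_i\bigl(2\delta(C_i)+K_i-\nu_i\bigr)=m_iK_i+2m_i\delta(C_i).
\]
Comparing with~\eqref{e:budget2} we see that there are no exceptional spheres and that $\delta(C_i)=0$ for all $i$.

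In both cases the $C_i$ are embedded, and a curve of index $-1$ among them has $w=0$. Finally, $2(c_1-\chi)=\ind-\chi$ is negative only for a sphere of index $0$ or a plane of index $-1$. The former would be an exceptional sphere and the latter would make $t$ a wall.
\end{proof}

\begin{prop}\label{p:wall}
Let $t$ be a wall, with plane $Z$ ending over $\gamma$, and let $T$ be a limit of constrained curves at time $t$. If $T$ has ends, then:
\begin{enumerate}
\item $Z$ is one of the $C_i$, and it is disjoint from the others;
\item all the other ends lie over $\gamma$, with direction opposite to that of $Z$;
\item the top level has no nodes;
\item the surface $\Theta$ obtained by gluing the inner pieces to the domains of the covers of $Z$ is a union of discs.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof sums run over the curves $C_i\ne Z$, and $\nu_i$ is the number of ends of $C_i$ over $\gamma$. Applying~(G) to $Z,C_i$, and then to $Z$ together with all the $C_i$, we get
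\[
\ind_i\ge\nu_i,\qquad \sum\ind_i\ge I(A)+\rk,\qquad \rk\ge\sum\nu_i.
\]
Since $c_1(Z)=0$, Lemma~\ref{l:inner}(4) gives $I(A)\ge\sum m_i\ind_i-\chi(\Theta)$.

By Lemma~\ref{l:inner}(1), each inner piece has a boundary circle which is not glued to a cover of $Z$. So $\chi(\Theta)$ is at most the number of disc components of $\Theta$. A disc component contains a single inner piece, with one such circle. By Lemma~\ref{l:inner}(1) and~(2), this circle corresponds to an end over $\gamma$ opposite to that of $Z$. Hence $\chi(\Theta)\le\sum m_i\nu_i$, and altogether
\[
\sum(m_i-1)(\ind_i-\nu_i)+\Bigl(\rk-\sum\nu_i\Bigr)\le0.
\]
Every term is nonnegative, so equality holds at each step. In particular there are no nodes, and each end counted by the $\nu_i$ bounds a disc in $\Theta$. Moreover $\rk=\sum\nu_i$, so no relation involves an end which is not over $\gamma$. But every end occurs in a relation of Lemma~\ref{l:inner}(1), hence all ends lie over $\gamma$. This proves (2), (3), (4) and the first half of~(1). Since there are no nodes, an intersection of $Z$ with another $C_i$ would persist as a double point of the embedded curve $S_n$.
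\end{proof}

\section{Construction of taming forms}\label{s:forms}

We keep the notation of Section~\ref{s:limits}, and we fix the class $a$. Let $\cT_t$ be the set of closed 2--forms in the class $a$ which vanish on $L$ and tame $J_t^R$ for all large $R$. Our aim here is to show that $\cT_t$ is nonempty away from the walls.

The \textbf{defect} of a 2--form $\eta$ at a point is the least $K\ge0$ such that $\eta(\xi,J\xi)\ge-K|\xi|^2$ for all tangent vectors $\xi$. It is subadditive. Suppose that $\eta$ is decomposable, and that its cooriented kernel makes an angle at most $\phi$ with a complex line. Then
\begin{equation}\label{e:defect}
\text{the defect of $\eta$ is $O(\phi^2|\eta|)$.}
\end{equation}
Indeed, $\eta$ is $|\eta|$ times the pull-back of the area form of $\C$ by a linear map $\ell'+\ell''$, where $\ell'$ is complex linear and $\ell''$ is antilinear of norm $O(\phi)$. Thus $\eta(\xi,J\xi)=|\eta|\,(|\ell'\xi|^2-|\ell''\xi|^2)$.

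\subsection*{Closed curves}
We start with a version of the tame inflation lemma (cf.~\cite{CPP24} and the references there). We include a proof because we need to adapt it to punctured curves.

\begin{lemma}\label{l:thom}
Let $S$ be a closed, connected, embedded $J$--holomorphic curve with $S^2\ge0$. Then $S$ has Thom forms with arbitrarily small defect, supported arbitrarily close to $S$.
\end{lemma}

\begin{proof}
Choose a tubular neighborhood whose fibers are complex along $S$, with a fiber norm $|\zeta|$. Choose a connection form $\alpha$, with integral $1$ over the fiber circles, such that $-d\alpha$ is the pull-back of a nonnegative form on $S$. Let $h$ be a nonincreasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $c>0$ put $h_c=h(|\zeta|/c)$ and
\[
\eta_c=-d(h_c\alpha)=-dh_c\wedge\alpha-h_c\,d\alpha.
\]
Both summands are decomposable, and their kernels are within angle $O(c)$ of complex lines. By~\eqref{e:defect} the second one has defect $O(c^2)$. The first one has defect $O(1)$ and is supported in $\{c\le|\zeta|\le2c\}$. These sets are disjoint for $c_j=3^{-j}c_0$, so the average of $\eta_{c_1},\dots,\eta_{c_N}$ has defect $O(1/N+c_0^2)$.
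\end{proof}

\subsection*{Punctured curves}

\begin{lemma}\label{l:thom2}
Let $t$ not be a wall and let $A$ be admissible. There is $\beta\in(0,1)$ such that, for every $\ep>0$, the class $\PD(A)$ is represented by a closed form with compact support in $X\setminus L$ whose $J_t$--defect is at most $\ep$ outside $U$ and at most $\ep|p|^{\beta/2}$ on $U\setminus L$.
\end{lemma}

\begin{proof}
By Theorem~\ref{t:GT} there is a limit $T=\sum m_iC_i$ of constrained curves at time $t$, and Proposition~\ref{p:nowall} applies to it. We use the same direction $v$ for the coordinates near all the ends, so that an end is a graph $y=s$ over $0<r\le r_0$ or over $-r_0\le r<0$. Along an end we use the level sets of $(r,\theta)$ as normal fibers, with coordinate
\[
\zeta=\re(y-s)/|r|+i\im(y-s).
\]
Since $c_1(C_i)\ge\chi(C_i)$, the trivial connection over the ends extends to a connection on the normal bundle of $C_i$ with nonnegative curvature. This defines $\eta_c$, as in Lemma~\ref{l:thom}, over the part of $C_i$ outside the ends. Where the tubular neighborhood is only immersed we add up the contributions of its finitely many sheets. The average over $c_1,\dots,c_N$ has defect $O(1/N+c_0^2)$ there.

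Let $g$ be a positive function of $|r|$, equal to $1$ near $r_0$ and to $|r/r_0|^\beta$ for $|r|\le r_0/2$. Near an end consider the graphs
\begin{equation}\label{e:graphs}
y=s+c\,\bigl(g\,|r|\re\xi+i\im\xi\bigr),\qquad \xi\in\C,\ |\xi|\le2.
\end{equation}
We continue $\eta_c$ over the end as the pull-back of $-dh(|\xi|)\wedge d\arg\xi/2\pi$ under the function $\xi$. Its norm is $O(1/(c^2g))$. By~(a), translating the end by $ic\im\xi$ keeps it holomorphic. So the graphs~\eqref{e:graphs} are within angle $O(cg)$ of complex lines, and by~\eqref{e:defect} the defect of $\eta_c$ is $O(g)$. Moreover $\eta_c$ is supported where $cg\le|\zeta|\le2c$, and at a given point this condition holds for $O(1+|\log g|)$ of the numbers $c_j$. Thus the average has defect $O(|r|^{\beta/2}/N)$. We now fix $N$ large and $c_0$ small.

It remains to close up the ends. Given $r_1\ll r_0$, over $r_1\le|r|\le2r_1$ we interpolate linearly between~\eqref{e:graphs} and the constant graphs
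\[
y=c\,\bigl(g(r_1)\,r_1(3+\re\xi)+i\im\xi\bigr),
\]
which are holomorphic by~(b). The interpolating graphs are within angle $O(r_1^\beta)$ of complex lines. So the defect in this region is $O(r_1^\beta/c^2)$, which is negligible compared with $r_1^{\beta/2}$ as $r_1\to0$.

By Lemma~\ref{l:inner}(1) and~(2), over each geodesic the ends of $T$ in the two directions have the same total multiplicity. Therefore the sum of our forms, with weights $m_i$, extends across $|r|\le r_1$ as the pull-back under $y$ of a nonnegative form. The extension has no defect, by~(b), and its support misses $\{\re y=0\}\supset L$. The resulting closed form is dual to a cycle whose class differs from $A$ by a multiple of $[L]=0$.
\end{proof}

\begin{prop}\label{p:tame}
If $t$ is not a wall, then $\cT_t$ is nonempty.
\end{prop}

\begin{proof}
For small $\tau_0>0$, the class $a-\tau_0[\om_t]$ and all nearby classes are represented by forms in $\cS$. Hence
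\[
a=\tau_0[\om_t]+\sum_{j=1}^l\tau_j\PD(A_j),
\]
with $\tau_j>0$ and $A_j$ admissible. Choose $\beta$ so that Lemma~\ref{l:thom2} holds for all the $A_j$.

Let $f$ be a positive function with $f'>0$, equal to $|p|$ near $\partial U$ and to a constant multiple of $|p|^{\beta/2}$ near $L$. Replace $\om_t$ on $U\setminus L$ by $\widetilde\om=d(f\,p\cdot dq/|p|)$. This form tames our structures for every $\lambda$, and $\widetilde\om(\xi,J_t\xi)$ is bounded below by a constant times $|p|^{\beta/2}|\xi|^2$. So, if the forms $\eta_j$ are given by Lemma~\ref{l:thom2} with $\ep$ small, then $\tau_0\widetilde\om+\sum\tau_j\eta_j$ tames $J_t$.

Finally, on a neighborhood of $L$ disjoint from the supports of the $\eta_j$, modify $f$ so that it is linear near $0$, keeping $f'>0$. Now $\widetilde\om$ is smooth, cohomologous to $\om_t$ and zero on $L$. The sum $\tau_0\widetilde\om+\sum\tau_j\eta_j$ belongs to $\cT_t$.
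\end{proof}

The set $\cT_t$ is convex, and its elements are joined to $\om_t$ by linear paths of taming forms. So, whenever $\cT_t$ is nonempty, the pairs $(\Om,L)$ with $\Om\in\cT_t$ lie in a single component
\[
\Phi(t)\in\pi_0(\cL_a).
\]
The structure $J_t^R$ does not depend on $t$ inside $U$, nor on $R$ outside $U$. Hence an element of $\cT_t$ lies in $\cT_{t'}$ for $t'$ near $t$. We conclude that $\Phi$ is defined and locally constant on an open set which contains every time that is not a wall.

\section{Crossing the walls}\label{s:walls}

In this section we show that $\Phi$ does not jump at a wall, and we deduce Theorem~\ref{t:main}. Let $t_0$ be a wall, with plane $Z$. Multiplying $a$ by a large constant, which affects nothing, we can write
\[
a=[\om']+\tau\PD(A),
\]
with $\tau>0$, $A$ admissible and $\om'$ as close to $\om_{t_0}$ as we like. Since $[L]=0$, we can take $\om'=\om_{t_0}$ on $U$. Then $\om'$ tames $J_t^R$ for all $R$ and all $t$ near $t_0$.

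Let $S$ be a connected $\om'$--symplectic surface in class $A$, and let $L'$ be an $\om'$--Lagrangian torus disjoint from $S$. Choose an $\om'$--tame $J$ making $S$ holomorphic. By Lemma~\ref{l:thom} there is a form $\Om=\om'+\tau\eta$ in the class $a$ which tames $J$ and vanishes on $L'$. We denote the component of $(\Om,L')$ by
\[
\Psi(S,L')\in\pi_0(\cL_a).
\]
For fixed $J$, the forms in the class $a$ which tame $J$ and vanish on $L'$ make up a convex set. Taming is an open condition, and the possible structures $J$ form a connected space. Hence $\Psi(S,L')$ is well defined. For the same reasons, and by isotopy extension, it does not change when $S$ and $L'$ move through disjoint surfaces which are respectively symplectic and Lagrangian. If $S$ is $J_t^R$--holomorphic and disjoint from $U_{1/R}$, we can take $\Om\in\cT_t$, so
\begin{equation}\label{e:PsiPhi}
\Psi(S,L)=\Phi(t).
\end{equation}

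The next lemma is the heart of the matter. The model in its last step is the one underlying the Chekanov torus and its wall-crossing~\cite{EP97,Au07}.

\begin{lemma}\label{l:cross}
Let $S_n$ be constrained $J_{t_n}^{R_n}$--curves in class $A$, with $t_n\to t_0$ and $R_n\to\infty$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item For every $\varrho>0$ and all large $n$, there is $p$ with $|p|<\varrho$ and $L_p\cap S_n=\emptyset$.
\item There is $\varrho>0$ such that, for all large $n$, $\Psi(S_n,L_p)$ takes the same value for all $p$ with $|p|<\varrho$ and $L_p\cap S_n=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that there is a limit $T$. If it has no ends, the curves $S_n$ avoid a fixed neighborhood of $L$ and both claims are clear. Otherwise Proposition~\ref{p:wall} applies. We choose coordinates $(r,\theta,y)$ so that the end of $Z$ lies in $r<0$ and the other ends lie in $r>0$.

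Fix a small $r_0$. By Lemma~\ref{l:inner}(2), for large $n$ the part of $S_n$ in $\{|r|\le4r_0,\ |\re y|\le r_0\}$ lies in the tube
\[
\{|r|\le4r_0,\ |\re y|<r_0/2,\ |\im y|<1/(4|v|)\}.
\]
We take $r_0$ so small that the covers $u_\alpha$ have no branch points there. The tori
\[
L_\pm=\{r=r_0,\ \re y=\pm r_0\}
\]
are of the form $L_p$ and are disjoint from $S_n$. Since $r_0$ is arbitrarily small, this proves~(1). We prove~(2) in four steps, for the tori $L_p$ with $|r|<r_0$ and $|\re y|<r_0$.

\smallskip\noindent\emph{Step 1: a neighborhood of the plane.}
Let $s$ be the function whose graph is the end of $Z$. Let $f_0(r)$ be a cutoff equal to $1$ on $[-3r_0,-2r_0]$ and supported in $(-4r_0,-r_0)$. We move $S_n$ and $Z$ inside the tube by $y\mapsto y-f_0s$. This map preserves the level sets of $(r,\theta)$, and it is $C^1$--close to the identity in the cylindrical metric, so it is realized by an isotopy of symplectic surfaces. Cut off the new $Z$ at $r=-2r_0$ and attach the annulus $\{y=0,\ -2r_0\le r\le3r_0\}$. The result is a symplectic disc $\Si$.

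Extend $(r,\theta)$ to polar coordinates on $\Si$ with $\om'|_\Si=dr\wedge d\theta$. Put $\mu=\pi|y|^2$ and $\varphi=\arg y/2\pi$. Since $Q(Z,Z)=-1$, the symplectic neighborhood theorem extends our chart over $\Si$ so that
\begin{equation}\label{e:model}
\om'=dr\wedge d\theta+d\bigl(\mu\,(d\varphi-f(r)\,d\theta)\bigr).
\end{equation}
Here $f=0$ for $r\ge-3r_0$ and $f=1$ near the center of $\Si$, and $y'=e^{-2\pi i\theta}y$ is a fiber coordinate over the whole of $\Si$. We take as domain of the chart the tube over $-5r_0/2\le r\le3r_0$ together with a thin neighborhood of $\Si$. By Proposition~\ref{p:wall}, for large $n$ the curve $S_n$ meets this domain in a union of discs, which over $r\le-2r_0$ converge smoothly to branched covers of $\Si$.

\smallskip\noindent\emph{Step 2: reduction to $L_\pm$.}
Suppose that $L_p=\{r=r_1,\ \re y=b\}$ is disjoint from $S_n$. Perturbing $r_1$, we may assume that $S_n$ is transverse to $\{r=r_1\}$. Each component of the part of $S_n$ over $\Si\cap\{r\le r_1\}$ has connected boundary. Indeed, it lies in one of the discs just mentioned, and a second boundary circle would enclose an interior maximum of $r$, contradicting~(b). Thus each component has its boundary on one side of $\re y=b$.

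Two components with boundaries on opposite sides, of degrees $d_1,d_2>0$ over $\Si$, would have intersection number $d_1d_2Q(Z,Z)\ne0$. This is impossible because $S_n$ is embedded. So all the boundaries lie on the same side. We can therefore move $b$ to $r_0$ or to $-r_0$, and then $r_1$ to $r_0$, keeping the torus disjoint from $S_n$. It remains to prove that $\Psi(S_n,L_+)=\Psi(S_n,L_-)$.

\smallskip\noindent\emph{Step 3: straightening the curve.}
Call an embedded surface in the chart \emph{braided} if it is positively transverse to the fibers except at finitely many points, where it is positively tangent to them. By~(b), $S_n$ is braided over $r\ge-3r_0$. By smooth convergence it is braided over the rest of $\Si$, except possibly near the finitely many branch values of the limit.

Near such a point choose foliations by $J_{t_n}$--holomorphic discs which converge as $n\to\infty$, the limit leaf through the point being $\om_{t_0}$--orthogonal to $Z$. The fibers of the chart are $\om'$--orthogonal to $Z$, and $\om'$ is close to $\om_{t_0}$, so leaves and fibers form a small angle. Hence there is a $C^1$--small isotopy, supported in a small ball and fixing $Z$, which takes the leaves to the fibers near the point. It keeps $S_n$ symplectic and, for large $n$, makes it braided.

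Multiplying the fibers by $\kappa\in(0,1]$ pulls back the form~\eqref{e:model} to
\[
(1-\kappa^2)\,dr\wedge d\theta+\kappa^2\om'.
\]
This has two consequences. A braided symplectic surface stays symplectic under this rescaling. Moreover, any compact family of braided surfaces becomes symplectic when $\kappa$ is small. The rescaling can be cut off over $2r_0\le r\le3r_0$, where $S_n$ is a union of graphs that are $C^1$--small in the cylindrical metric. So, after rescaling, we may apply to $S_n$ any isotopy through braided surfaces supported in $r<2r_0$.

We first lift an isotopy of $\Si$ which moves all the branch values into $3r_0/2<r<2r_0$. Over the disc $r\le3r_0/2$ the surface now consists of disjoint sections, and a fiber-preserving isotopy turns them into constant sections $y'=y_j$, with $|y_j|$ as small as we like. None of these isotopies meets $L_\pm$. We call the resulting surface $S$.

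\smallskip\noindent\emph{Step 4: a circle action.}
Put $r'=r+(1-f)\mu$ and $\varphi'=\varphi-\theta$. Then~\eqref{e:model} becomes
\[
\om'=dr'\wedge d\theta+d\mu\wedge d\varphi'.
\]
For small $\delta$, the set $\{r'\le5r_0/4,\ |y'|\le\delta\}$ is a symplectic product of discs $D\times D_\delta$, which $S$ meets in the discs $D\times\{y_j\}$. To compute $\Psi(S,L_\pm)$ we take $J$ to be split on $D\times D_\delta$. In Lemma~\ref{l:thom} we use the product neighborhoods and the trivial connection along these discs. Then
\[
\Om=dr'\wedge d\theta+\sigma\quad\text{on } D\times D_\delta,
\]
where $\sigma$ is an area form on $D_\delta$ which is standard near the boundary. By Moser's theorem, after a diffeomorphism of $D_\delta$ supported in its interior we have $\sigma=d\widetilde\mu\wedge d\varphi'$. Here $\widetilde\mu$ is an increasing function of the radius, equal to $\mu$ near $\partial D_\delta$.

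The function $r'-\widetilde\mu$ generates a circle action on $D\times D_\delta$ with weights $(1,-1)$. Near $D\times\partial D_\delta$, in the region $r\ge-3r_0$, it coincides with $r$. Let $H$ be the hypersurface given by $r'-\widetilde\mu=r_0$ inside $D\times D_\delta$, and by $r=r_0$, $|\re y|\le r_0$ outside. Changing the level slightly, we may assume that $H$ misses the fixed point. Then $H\cap(D\times D_\delta)$ is a solid torus on which the circle acts freely, with quotient a disc. Hence the characteristics of $H$ are the fibers of a circle bundle over an annulus, and $\partial H=L_+\cup L_-$. The preimages of the circles sweeping out this annulus form an $\Om$--Lagrangian isotopy from $L_+$ to $L_-$. Therefore $\Psi(S,L_+)=\Psi(S,L_-)$.
\end{proof}

\begin{prop}\label{p:const}
The function $\Phi$ is constant.
\end{prop}

\begin{proof}
It suffices to show that $\Phi$ takes a single value near each wall $t_0$. Arguing by contradiction from Lemma~\ref{l:cross}(2), and then from Lemma~\ref{l:cross}(1), we find $\varrho>0$, an integer $R_0$ and an interval around $t_0$ with the following property. If $t$ is in the interval, $R\ge R_0$ and $S$ is a constrained $J_t^R$--curve, then some $L_p$ with $|p|<\varrho$ is disjoint from $S$, and $\Psi(S,L_p)$ is the same for all such $p$. Call this value $\Psi(S)$. Since disjointness is an open condition, $\Psi(S)$ is constant along arcs of constrained curves.

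Choose generic times $t_-<t_+$ in the interval. By the last part of Proposition~\ref{p:nowall}, for large $R$ all the constrained curves at times $t_\pm$ avoid a fixed neighborhood of $L$. By Theorem~\ref{t:GT} there is an arc joining two of them, $S_-$ and $S_+$. Using~\eqref{e:PsiPhi} we get
\[
\Phi(t_-)=\Psi(S_-)=\Psi(S_+)=\Phi(t_+).
\]
Generic times are dense and $\Phi$ is locally constant on its open domain, so $\Phi$ takes one value on the interval.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Given $(\om,L)\in\cL$, apply Proposition~\ref{p:tame} to the constant path $\om_t=\om$. We obtain $\Om\in\cT_t$, and the linear path from $\om$ to $\Om$ joins $(\om,L)$ to a pair in $\cL_a$. This proves surjectivity.

Now let $(\om_t,L_t)$ be a path in $\cL$ with endpoints in $\cL_a$. By isotopy extension and the parametric Weinstein neighborhood theorem, we can pull it back by an isotopy of $X$ so that $L_t=L$ and all the forms are standard on $U$. This does not change the components of the endpoints in $\cL_a$. For $i=0,1$ we have $\om_i\in\cT_i$, so $\Phi(i)$ is the component of $(\om_i,L)$. These two components agree by Proposition~\ref{p:const}.
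\end{proof}

\section{Ruled surfaces}\label{s:ruled}

We now prove Theorem~\ref{t:ruled}. Let $(X,\om)$ be as in its statement, and let $L$ be a Lagrangian torus. We use Section~\ref{s:limits} with $\om_t=\om$ and a fixed generic time, so that all simple curves are regular and have nonnegative index. By~\cite{McD90,LL01}, $X$ contains a symplectic sphere of square zero. If $F$ is its class, the embedded $J^R$--holomorphic spheres in class $F$ pass through a dense set of points. In this section, a limit is a limit of such spheres. Every point of $X\setminus L$ lies on a limit, and spheres passing closer and closer to $L$ give a limit with ends. The next two lemmas adapt~\cite[Section~5]{DGI16} to the present setting.

\begin{lemma}\label{l:broken}
If a limit $T_0$ has ends, then its top level is a chain, joined by inner annuli, which begins and ends with simple planes of index $1$ and otherwise consists of cylinders of index $0$. Each simple curve $C$ of $T_0$ satisfies $Q(C,C')=0$ for every simple curve $C'$ of every limit. In particular, the two planes are embedded and have simple ends.
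\end{lemma}

\begin{proof}
We have $I(F)=2$. The graph formed by the $u_\alpha$ and the inner pieces is a forest, and inner pieces are never leaves. Hence at least two of the $u_\alpha$ are planes. A plane has odd index, which is at least $3$ if the plane is multiply covered. So equality holds in Lemma~\ref{l:inner}(4), and the first claim follows.

The curves of $T_0$ are not closed, so they have nonnegative self-intersection by~\eqref{e:adj}. Thus, for any limit $T$, all the terms in
\[
0=F\cdot F=Q(T_0,T)+2\Area(\Delta(T_0),\Delta(T))
\]
are nonnegative, and they all vanish. By~\eqref{e:adj}, a plane of index $1$ with $Q=0$ has $w=0$.
\end{proof}

\begin{lemma}\label{l:solid}
The torus $L$ bounds an embedded solid torus $V$ foliated by symplectic discs, which near $L$ are the level sets of $y$ in $\{r\ge0,\ \re y=0\}$. Moreover, there is a symplectic sphere $S$ of square zero which meets $V$ exactly in one of the discs, and which near $L$ is a level set of $y$.
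\end{lemma}

\begin{proof}
Let $\cP$ be the set of simple planes $P$ of index $1$ such that $Q(P,T)=0$ for every limit $T$. It is nonempty by Lemma~\ref{l:broken}. Each $P\in\cP$ is a component of any limit passing through one of its points, by Lemma~\ref{l:pos}. So $P$ is embedded, its end is simple, and $Q(P,P)=0$.

Consider a sequence $P_n\in\cP$ of bounded area which converges to a building. Cutting along $\partial U_\varrho$ and counting indices as in Lemma~\ref{l:broken}, we see that the top level has no nodes and consists of a simple plane $P'$ of index $1$ and of cylinders. For any limit $T$, the intersections of $P_n$ with a translate of $T$ inside $U_\varrho$ are positive by~(a), and the cylinders have nonnegative intersection with $T$. Hence $0\le Q(P',T)\le Q(P_n,T)=0$, that is, $P'\in\cP$. It follows that the area attains its minimum on $\cP$.

If the $P_n$ have minimal area, the top level is just $P'$. The lower levels are then cylinders joining homologous geodesics, so they are trivial. Thus the planes of minimal area in $\cP$ form a compact set, which is also open in the moduli space of planes. Let $\{P_\vartheta\}$ be one of its components, a circle.

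Since $Q(P_\vartheta,P_{\vartheta'})=0$, distinct planes in this family are disjoint and end over distinct geodesics. The same holds infinitesimally (cf.~\cite{We10}). For a nonzero normal deformation, the number of zeros and the asymptotic winding number are nonnegative and add up to $c_1-\chi=0$, while a decaying deformation has positive winding number. Hence we may parametrize the family by position, and it sweeps out an embedded $S^1\times\C$. The ends are graphs $y=i\vartheta+s_\vartheta$, where $s_\vartheta$ and $\partial_\vartheta s_\vartheta$ decay exponentially. Cutting off $s_\vartheta$ for small $r$ keeps the graphs symplectic and disjoint, and produces $V$.

There are only countably many simple curves of index $0$. Choose $\vartheta$ so that none of them has an end over the same geodesic as $P_\vartheta$. By Lemmas~\ref{l:broken} and~\ref{l:inner}(2), a limit containing $P_\vartheta$ consists of $P_\vartheta$ and of a second plane, with the opposite end. This plane is disjoint from all the planes of our family, by Lemma~\ref{l:pos}. Cutting off its end in the same way and joining it to the disc coming from $P_\vartheta$, we obtain $S$.
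\end{proof}

\begin{prop}\label{p:deform}
The pair $(\om,L)$ is joined in $\cL$ to a pair $(\om,L')$ with $L'$ thin.
\end{prop}

\begin{proof}
Let $D=S\cap V$. Both planes making up $S$ have $Q=0$. So we can extend $y$ to a product neighborhood of $S=\{y=0\}$ in such a way that $V$ meets it in $D\times\{\re y=0\}$, with leaves the level sets of $y$. Let $\eta$ be the pull-back under $y$ of a nonnegative form which is positive near $0$, with support so small that the level sets involved are symplectic. Then $\om\wedge\eta\ge0$, $\eta^2=0$ and $\eta|_V=0$. Hence $\om+K\eta$ is symplectic for all $K\ge0$, and it vanishes on $L$.

The characteristics of $V$ are transverse to the leaves. Their return map on $D$ preserves area, and near $\partial D$ it is a rotation. It is therefore the composition of a rigid rotation and of a Hamiltonian diffeomorphism supported in the interior of $D$. So there is a function $h$ on $V$, supported away from $L$ and arbitrarily close to $D$, such that the characteristics of $\om|_V+dh\wedge d\im y$ have a rigid rotation as their return map. Extend $h$ to $X$, with support disjoint from $L$ and contained in $\{\eta\ne0\}$. Since $\eta\wedge d\im y=0$, for large $K$ the forms
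\[
\om+K\eta+u\,dh\wedge d\im y,\qquad u\in[0,1],
\]
are all symplectic, and they vanish on $L$.

For the last of these forms, the invariant circles of the return map sweep out Lagrangian tori in $V$, which shrink from $L$ to a closed characteristic $\gamma$. By the coisotropic neighborhood theorem, $V$ is given near $\gamma$ by $\{p=\kappa|y|^2\}\subset T^*S^1\times\C$ for some constant $\kappa$, and the small tori are thin. We now run the path of forms backwards. Charts around $\gamma$ can be chosen to depend continuously on the form, so we can carry along a thin torus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ruled}]
By Proposition~\ref{p:deform} and Corollary~\ref{c:main}(2), $L$ is Lagrangian isotopic to the image of a thin torus under a symplectomorphism, which is again a thin torus. As observed in Section~\ref{s:intro}, a thin torus is determined up to Lagrangian isotopy by the unoriented free homotopy class of its core. Conversely, the core generates the image of the fundamental group of the torus in $\pi_1(X)$. This is the fundamental group of the base, which is torsion-free. So the torus determines its core up to conjugation and inversion.
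\end{proof}

\end{document}
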